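\documentclass[oneside,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\md}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\DeclareMathOperator{\Loss}{Loss}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{Boundary influence in two-dimensional random-field ferromagnets with long-range interactions}
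\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}
\parbox{13cm}{\textbf{Abstract.} We study ferromagnetic spin systems on $\Z^2$ in a Gaussian random field, where the interaction between $x$ and $y$ is at most of order $|x-y|^{-\alpha}$. For every $\alpha>3$, we show that the expected influence of the boundary condition at distance $L$ is $O(L^{2-\alpha})$. This holds for arbitrarily weak disorder and uniformly in the temperature, zero included. For the long-range random-field Ising model the order $L^{2-\alpha}$ is exact, and the range $\alpha>3$ cannot be enlarged. The spins may take values in any compact subset of the line, and many-body interactions are allowed. We deduce that the susceptibility is bounded. We also obtain exponential decay for all finite-range pair interactions with finitely many spin values, such as the random-field Blume--Capel model.}
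\end{center}

\let\thefootnote\relax\footnotetext{{\sl MSC Class}: 60K35, 82B20, 82B44}

\tableofcontents

\section{Introduction}

Consider the Ising model on $\Z^2$ in which a configuration $\sigma\in\{-1,1\}^{\Z^2}$ has the formal weight
\begin{equation}\label{eq:ising}
\exp\Big(\beta\sum_{\{x,y\}}\frac{\sigma_x\sigma_y}{|x-y|^{\alpha}}+\beta\sum_x h_x\sigma_x\Big).
\end{equation}
Here $\alpha>2$, $|\cdot|$ is any norm, and the $h_x$ are independent Gaussian variables with mean $\bar h$ and variance $\eps^2>0$. Let $m(L)$ be the expected difference between the magnetizations at the origin under plus and under minus boundary conditions at distance $L$.

Following the prediction of Imry and Ma \cite{IM}, Aizenman and Wehr \cite{AW} proved that $m(L)\to0$ for $\alpha>3$, at all temperatures and for all $\eps>0$. Their argument gives no rate. For $2<\alpha\le3$, Ding, Huang and Maia \cite{DHM} proved that the model with $\bar h=0$ is ordered when $\eps$ and the temperature are small, so that $m(L)$ does not tend to zero. Rates are known when the interaction has finite range. In that case Aizenman and Peled \cite{AP} proved a power-law bound with a small exponent depending on $\eps$. For the nearest-neighbor interaction, Ding and Xia \cite{DX} and Aizenman, Harel and Peled \cite{AHP} proved exponential decay. For the model \eqref{eq:ising} we know of no rate, and of no result that excludes a critical point with infinite susceptibility. We determine the order of $m(L)$ for all $\alpha>3$, by a method that applies to general monotone spin systems.

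\subsection{Main results}

Let $S\subset[-1,1]$ be a compact set containing $\pm1$, and let $\lambda$ be a probability measure with support $S$. An interaction is a family of continuous functions $\Phi_A:S^A\to\R$, indexed by the finite sets $A\subset\Z^2$, with $\sum_{A\ni x}\|\Phi_A\|_\infty<\infty$ for all $x$. We assume that it is invariant under translations by $q\Z^2$ for some integer $q\ge1$. For a finite set $\Lambda$ and $\sigma\in S^{\Z^2}$ put $H_\Lambda(\sigma)=\sum_{A\cap\Lambda\neq\emptyset}\Phi_A(\sigma)$. We write $\|\cdot\|$ for the $\infty$-norm and set $J(z)=J_0\|z\|^{-\alpha}$ for $z\ne0$. Our standing assumption is that
\begin{equation}\label{eq:ferro}
0\le H_\Lambda(\sigma+a\one_x+b\one_y)-H_\Lambda(\sigma+a\one_x)-H_\Lambda(\sigma+b\one_y)+H_\Lambda(\sigma)\le J(x-y)\,ab
\end{equation}
for all $x\in\Lambda$, $y\neq x$, $\sigma\in S^{\Z^2}$, and all $a,b\ge0$ with $\sigma_x+a,\sigma_y+b\in S$. The left inequality says that the system is ferromagnetic, and the right one bounds the strength of the interaction. Both hold for $\Phi_{\{x,y\}}=J_{xy}\sigma_x\sigma_y$ with $0\le J_{xy}\le J(x-y)$ and arbitrary one-site terms.

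For $\beta\in(0,\infty)$, a field $h$ and a boundary condition $\tau\in S^{\Lambda^c}$, the Gibbs measure is
\[
\mu^\tau_{\Lambda,h}(\md\sigma)=\exp\Big(\beta\Big[H_\Lambda(\sigma)+\sum_{x\in\Lambda}h_x\sigma_x-F^\tau_\Lambda(h)\Big]\Big)\prod_{x\in\Lambda}\lambda(\md\sigma_x),\qquad \sigma=\tau\text{ on }\Lambda^c,
\]
where the free energy $F_\Lambda^\tau(h)$ is the normalizing constant. We denote the expectation by $\langle\cdot\rangle^\tau_{\Lambda,h}$, and we write $\tau=\pm$ for the constant boundary conditions $\pm1$. For $\beta=\infty$ we use the point mass at the maximizer of $H_\Lambda(\sigma)+\sum_{x\in\Lambda} h_x\sigma_x$. As above, the $h_x$ are independent with law $N(\bar h,\eps^2)$, and $\p$ and $\E$ refer to this randomness. With $\Lambda_L(x)=\{y\in\Z^2:\|y-x\|\le L\}$ we define
\[
\Delta_x^\Lambda(h)=\langle\sigma_x\rangle^+_{\Lambda,h}-\langle\sigma_x\rangle^-_{\Lambda,h},
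\qquad
m(L)=\max_{x\in\Z^2}\E\big[\Delta_x^{\Lambda_L(x)}\big].
\]

\begin{theorem}\label{theo:main}
Let $\alpha>3$ and $\eps>0$. There is a constant $C<\infty$, depending only on $\alpha$, $J_0/\eps$ and $q$, such that
\[
m(L)\le C L^{2-\alpha}
\]
for all $L\ge1$, all $\beta\in(0,\infty]$ and all $\bar h\in\R$.
\end{theorem}

The quantity $L^{2-\alpha}$ is the order of the field that the boundary spins exert directly on the origin. So the bound is sharp for the Ising model.

\begin{corollary}\label{coro:ising}
In the model \eqref{eq:ising}, for all $\alpha>3$, $\eps>0$, $\bar h\in\R$ and $\beta\in(0,\infty]$ there are constants $0<c<C<\infty$ such that
\[
cL^{2-\alpha}\le m(L)\le CL^{2-\alpha}\qquad\text{for all }L\ge1.
\]
\end{corollary}

By the result of \cite{DHM} quoted above, the assumption $\alpha>3$ cannot be weakened. The next statement shows that the susceptibility never diverges in this range.

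\begin{corollary}\label{coro:smooth}
Let $\alpha>3$ and $\eps>0$. For each $x$, the mean magnetization $\lim_{L\to\infty}\E\langle\sigma_x\rangle^{\pm}_{\Lambda_L(x),h}$ does not depend on the sign. It is a $C^k$ function of $\bar h$ for every integer $k<\alpha-2$, and in particular for $k=1$. These derivatives are bounded uniformly in $\bar h\in\R$ and $\beta\in(0,\infty]$.
\end{corollary}

If the interaction has finite range, Theorem \ref{theo:main} applies with every $\alpha$, and $m(L)$ decays faster than any power. For pair interactions this improves further.

\begin{theorem}\label{theo:exp}
Suppose that $S$ is finite, and that $\Phi_A=0$ whenever $A$ has more than two elements or diameter larger than some $r<\infty$. For every $\eps>0$ there are constants $0<c<C<\infty$ such that $m(L)\le Ce^{-cL}$ for all $L\ge1$, $\beta\in(0,\infty]$ and $\bar h\in\R$.
\end{theorem}

For the nearest-neighbor Ising model this is the theorem of \cite{DX,AHP}. The statement also covers higher spins, the Blume--Capel model with any crystal field, and these models on a slab $\Z^2\times\{0,\ldots,q-1\}$, which we identify with $\Z^2$ via $(x_1,x_2,i)\mapsto(qx_1+i,x_2)$.

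\subsection{The controlled model}\label{subsec:control}

Our proof cuts configurations apart, glues them together and compares their energies. To do this at positive temperature, we represent the Gibbs measure as the ground state of another spin system with the same interaction, whose spins are stochastic processes.

Fix a finite set $\Lambda$ and $\beta<\infty$. Let $g:\R\to S$ be a non-decreasing function that maps the standard Gaussian measure to $\lambda$. Let $\xi=(\xi_x)_{x\in\Lambda}$ be a standard Brownian motion in $\R^\Lambda$ on an auxiliary probability space with expectation $\bE$. A {\sl drift} is a process $U(t)=\int_0^tu(s)\,\md s$, $t\in[0,1]$, with values in $\R^\Lambda$, where $u$ is progressively measurable for the filtration of $\xi$ and $\bE\int_0^1|u|_2^2\,\md s<\infty$. A {\sl state} $X=(U,\tau)$ consists of a drift and a deterministic boundary condition. Its spins are the random variables
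\[
\sigma_x(X)=g\big(\xi_x(1)+U_x(1)\big)\ \text{ for }x\in\Lambda,\qquad\sigma_x(X)=\tau_x\ \text{ for }x\notin\Lambda .
\]
Its {\sl value} in the field $h$ is
\[
V_h(X)=\bE\Big[H_\Lambda(\sigma(X))+\sum_{x\in\Lambda}h_x\sigma_x(X)-\frac1{2\beta}\sum_{x\in\Lambda}\int_0^1u_x(s)^2\,\md s\Big],
\]
and its {\sl loss} is $\Loss_h(X)=F^\tau_\Lambda(h)-V_h(X)$. We identify drifts that agree almost surely. The following lemma is the formula of Bou\'e and Dupuis \cite{BD} together with F\"ollmer's description of the optimizer \cite{Fo}; see also \cite{Le}. We recall the short proof.

\begin{lemma}\label{lem:control}
Every state satisfies $\Loss_h(X)\ge0$. For each $\tau$ and $h$ there is exactly one state $X^\tau(h)$ with boundary condition $\tau$ and loss zero, and its spins have law $\mu^\tau_{\Lambda,h}$.
\end{lemma}

\begin{proof}
For $y\in\R^\Lambda$ let $G(y)=\beta[H_\Lambda(\sigma)+\sum_{x\in\Lambda} h_x\sigma_x]$, where $\sigma_x=g(y_x)$ on $\Lambda$ and $\sigma=\tau$ elsewhere. This function is bounded. Hence $\Psi(t,y)=\log\bE\, e^{G(y+\xi(1-t))}$ is bounded and is smooth for $t<1$, and its spatial derivatives are bounded on $[0,t_0]\times\R^\Lambda$ for each $t_0<1$. We have $\Psi(0,0)=\beta F_\Lambda^\tau(h)$, and $e^\Psi$ solves the backward heat equation. For $Y=\xi+U$ and $t<1$, It\^o's formula gives
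\begin{equation}\label{eq:ito}
\bE\,\Psi(t,Y(t))-\frac12\bE\int_0^t|u|_2^2\,\md s=\Psi(0,0)-\frac12\bE\int_0^t\big|u(s)-\nabla\Psi(s,Y(s))\big|_2^2\,\md s .
\end{equation}
By martingale convergence, $\Psi(t,\xi(t))\to G(\xi(1))$ almost surely as $t\uparrow1$. By Girsanov's theorem the law of $Y$ is absolutely continuous with respect to that of $\xi$, so also $\Psi(t,Y(t))\to G(Y(1))$. Thus
\[
\Loss_h(X)=\frac1{2\beta}\bE\int_0^1|u(s)-\nabla\Psi(s,Y(s))|_2^2\,\md s.
\]
This vanishes exactly when $\md Y=\nabla\Psi(t,Y)\,\md t+\md\xi$. That equation has a unique strong solution on $[0,1)$, whose drift has finite energy by \eqref{eq:ito}. The solution is the Doob transform of Brownian motion by $e^\Psi$. Hence $Y(1)$ has density $e^{G-\Psi(0,0)}$ with respect to the Gaussian measure, which is the last claim.
\end{proof}

The stochastic differential equation has additive noise and depends smoothly on $h$, so $X^\tau(h)$ can be taken jointly measurable in $h$ and $\xi$. All states below are built from finitely many such optimizers by taking minima and maxima and by finite case distinctions. Their values are therefore measurable functions of $h$.

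\subsection{Notation}

We write $\Lambda_L=\Lambda_L(0)$, $a_+=\max(a,0)$ and $v\cdot h=\sum_xv_xh_x$, and $|v|_2$ is the Euclidean norm. The symbol $\avg$ denotes an arithmetic mean. We drop the index $\Lambda$ when the volume is fixed.

Two reductions are used throughout. First, the maximum of $H_\Lambda(\sigma)+\sum_{x\in\Lambda} h_x\sigma_x$ is a convex function of $h$, and every maximizer is a subgradient. So the maximizer is unique for almost every $h$, and then the Gibbs measure converges to it as $\beta\to\infty$. Since our bounds are uniform for large $\beta$, it suffices to prove them for $\beta<\infty$. Second, we can absorb $\bar h$ into the one-site terms, which do not enter \eqref{eq:ferro}, and replace $(\Phi,\beta)$ by $(\Phi/\eps,\beta\eps)$. So, except in the proofs of the corollaries, the $h_x$ are standard Gaussian. We always assume $\alpha>3$. In Sections \ref{sec:exchange} and \ref{sec:tension} and in the proof of Theorem \ref{theo:main}, the constants $c,C$ depend only on $\alpha,J_0,q$, and on further parameters shown as subscripts.

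\subsection{Related work}

The first quantitative version of the Aizenman--Wehr theorem for the Ising model is due to Chatterjee \cite{Ch}. Dario, Harel and Peled \cite{DHP} obtained quantitative bounds on spatial averages for a wide class of systems that need not be monotone; in two dimensions these decay like a power of $\log\log L$. Jahnel, Kamecke and K\"ulske \cite{JKK} proved uniqueness for the random-field Widom--Rowlinson model. Our results say nothing about non-monotone systems, and \eqref{eq:ferro} excludes hard-core constraints.

The works closest to ours are \cite{AP,DX,AHP}. From \cite{AP} we take the surface tension $T$, its integral representation, and the idea of comparing a lower bound of order $Lm(CL)$ with an upper bound of order $Lm(L)$. To go beyond a small power of $L$, one has to make the constant in the upper bound small. In \cite{DX,AHP} this is done by proving that paths of disagreement are tortuous, with the theorem of Aizenman and Burchard \cite{AB}. That proof uses that a circuit of disagreement shields its interior and acts on it like the extreme boundary conditions. This fails for long-range interactions, and also for spins with more than two values. We do not use paths of disagreement in the proof of Theorem \ref{theo:main}. We do use the part of the disagreement that survives a shift of the field, a notion that comes from \cite{DX}.

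In place of tortuosity, we lower the energy of a domain wall by deforming it on many scales. This idea goes back to Binder \cite{Bi} and, in another context, to Leighton and Shor \cite{LS}. Ding and Wirth \cite{DW} used it to study the correlation length of the nearest-neighbor model. In our setting the wall separates two phases that are unknown, that differ only slightly, and that change with the field. Lemma \ref{lem:gain} deals with this by exchanging pieces between walls that belong to two different fields. The lattice arguments in Section \ref{sec:exchange} are of the kind developed by Topkis \cite{To}. Section \ref{sec:finite} combines Sheffield's cluster swapping \cite{Sh} with a standard coarse graining, in the same way as the last step of \cite{AHP}.

\section{Comparing states and fields}\label{sec:exchange}

This section collects two tools. Section \ref{subsec:exchange} contains a deterministic inequality for exchanging parts of two states, which is the only place in the proof of Theorem \ref{theo:main} where \eqref{eq:ferro} is used. Section \ref{subsec:shift} bounds the response to a small shift of the field.

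\subsection{The exchange inequality}\label{subsec:exchange}

For states $X=(U,\tau)$ and $X'=(U',\tau')$ we write $X\le X'$ if $\tau\le\tau'$ and, almost surely, $U_x(t)\le U_x'(t)$ for all $x$ and $t$. This implies $\sigma(X)\le\sigma(X')$. We define $X\wedge X'$ and $X\vee X'$ by taking pointwise minima and maxima of the drifts and of the boundary conditions. These are again states, and their spins are $\sigma(X)\wedge\sigma(X')$ and $\sigma(X)\vee\sigma(X')$. For $B\subset\Lambda$, let $X\wedge_BX'$ be the state obtained from $X$ by replacing $U_x$ with $U_x\wedge U_x'$ for $x\in B$. It has the boundary condition of $X$. We define $X\vee_BX'$ likewise.

\begin{lemma}\label{lem:exchange}
Let $X,X'$ be states, let $h,h'$ be fields, and let $B\subset\Lambda$. Put $e_x=(\sigma_x(X)-\sigma_x(X'))_+$ for $x\in\Z^2$. Then
\begin{multline*}
V_h(X\wedge_BX')+V_{h'}(X'\vee_BX)-V_h(X)-V_{h'}(X')\\
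\ge\sum_{x\in B}(h'_x-h_x)\bE[e_x]-\sum_{x\in B}\sum_{y\in\Z^2\setminus B}J(x-y)\bE[e_xe_y].
\end{multline*}
\end{lemma}

\begin{proof}
For almost every $t$, the derivatives of $U_x\wedge U_x'$ and $U_x\vee U_x'$ are $u_x$ and $u_x'$ in some order. So the integrals of $u^2$ cancel on the left-hand side. Write $\sigma=\sigma(X)$ and $\sigma'=\sigma(X')$. The new states have the spins $\sigma-e\one_B$ and $\sigma'+e\one_B$. Hence the field terms give the first sum on the right-hand side.

For the interaction, let $\zeta=\sigma\wedge\sigma'$ and $\Gamma(a)=H_\Lambda(\zeta+a+e\one_B)-H_\Lambda(\zeta+a)$. The change of the interaction terms is $\Gamma(\sigma'-\zeta)-\Gamma(e\one_{B^c})$. Both arguments $a$ are non-negative and vanish on the support of $e\one_B$. Raising one coordinate at a time, and using \eqref{eq:ferro} and the continuity of $H_\Lambda$ in the product topology, we get for both of them
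\[
0\le\Gamma(a)-\Gamma(0)\le\sum_{x\in B}\sum_{y\ne x}J(x-y)e_xa_y .
\]
We use the lower bound for $a=\sigma'-\zeta$ and the upper bound for $a=e\one_{B^c}$, and take expectations.
\end{proof}

Suppose that $\tau\le\tau'$ and $h\le h'$, and take $B=\Lambda$. Then $e$ vanishes outside $B$, and we obtain
\begin{equation}\label{eq:supermodular}
V_h(X\wedge X')+V_{h'}(X\vee X')\ge V_h(X)+V_{h'}(X').
\end{equation}

\begin{corollary}\label{coro:lattice}
\begin{enumerate}
\item[(a)] If $\tau\le\tau'$ and $h\le h'$, then $X^\tau(h)\le X^{\tau'}(h')$.
\item[(b)] If $X_1,\ldots,X_k$ have the same boundary condition, then $\Loss_h(\bigvee_iX_i)\le\sum_i\Loss_h(X_i)$.
\item[(c)] If $X_1,\ldots,X_k\ge X$ differ from $X$ only on pairwise disjoint subsets of $\Lambda$, then
\[
V_h\Big(\bigvee_iX_i\Big)-V_h(X)\ge\sum_i\big(V_h(X_i)-V_h(X)\big).
\]
The same holds for $\bigwedge_iX_i$ if $X_1,\ldots,X_k\le X$.
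\end{enumerate}
\end{corollary}

\begin{proof}
For (a), inequality \eqref{eq:supermodular} shows that $X^\tau(h)\wedge X^{\tau'}(h')$ has loss zero in the field $h$. By uniqueness it equals $X^\tau(h)$. Parts (b) and (c) follow by induction from \eqref{eq:supermodular} with $h=h'$. For (b) we use that losses are non-negative. For (c) we use that $(\bigvee_{i<k}X_i)\wedge X_k=X$, respectively $(\bigwedge_{i<k}X_i)\vee X_k=X$.
\end{proof}

Part (a) contains the usual stochastic monotonicity of $\mu^\tau_{\Lambda,h}$ in $\tau$ and $h$. Conditioning on the spins outside a smaller set gives
\begin{equation}\label{eq:domain}
\langle\sigma_x\rangle^-_{\Lambda',h}\le\langle\sigma_x\rangle^\tau_{\Lambda,h}\le\langle\sigma_x\rangle^+_{\Lambda',h}\qquad\text{for }x\in\Lambda'\subset\Lambda .
\end{equation}
In particular, $m(L)$ is non-negative and non-increasing.

\subsection{Shifting the field}\label{subsec:shift}

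For a deterministic, finitely supported $v$ and a bounded or non-negative function $G$ we have
\begin{equation}\label{eq:CM}
\E[G(h+v)]=\E\big[G(h)\,e^{v\cdot h-|v|_2^2/2}\big].
\end{equation}

\begin{lemma}\label{lem:response}
Let $p>1$, $L=3^N$ and $x\in\Z^2$, and let $s$ be a real number with $|s|\le1/(2L+1)$. Then, for either sign,
\[
\Big|\E\langle\sigma_x\rangle^\pm_{\Lambda_L(x),h+s}-\E\langle\sigma_x\rangle^\pm_{\Lambda_L(x),h}\Big|\le C_p|s|\Big(1+\sum_{i=0}^{N-1}3^i\,m(3^i)^{1-1/p}\Big).
\]
\end{lemma}

\begin{proof}
We have $\langle\sigma_x\rangle^\pm_{\Lambda_L(x),h}=\sum_{i=0}^N\psi_i(h)$, where
\begin{equation}\label{eq:psi}
\psi_0(h)=\langle\sigma_x\rangle^\pm_{\Lambda_1(x),h},\qquad
\psi_i(h)=\langle\sigma_x\rangle^\pm_{\Lambda_{3^i}(x),h}-\langle\sigma_x\rangle^\pm_{\Lambda_{3^{i-1}}(x),h}\quad(i\ge1).
\end{equation}
Here $|\psi_i|\le2$, and $\E|\psi_i|\le m(3^{i-1})$ for $i\ge1$ by \eqref{eq:domain}. The function $\psi_i$ depends only on the field in $\Lambda_{3^i}(x)$. By \eqref{eq:CM},
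\begin{equation}\label{eq:psi shift}
\E[\psi_i(h+s)]=\E\big[\psi_i(h)e^{tZ-t^2/2}\big],\qquad t=(2\cdot3^i+1)s,
\end{equation}
where $Z$ is the standard Gaussian variable obtained by normalizing the sum of the field over this box. Since $|t|\le1$, the $L^p$-norm of $e^{tZ-t^2/2}-1$ is at most $C_p|t|$. H\"older's inequality gives
\[
|\E[\psi_i(h+s)]-\E[\psi_i(h)]|\le C_p|s|3^i(\E|\psi_i|)^{1-1/p},
\]
and we sum over $i$.
\end{proof}

\section{The surface tension}\label{sec:tension}

Throughout this section $L=3^N$ is large, $\Lambda=\Lambda_{5L}$, and $f=(2L+1)^{-1}\one_{\Lambda_L}$, so that $|f|_2=1$. We study the surface tension
\[
T(h)=F^+(h+f)+F^-(h-f)-F^-(h+f)-F^+(h-f).
\]
The two phases that we compare are
\[
P(h)=X^+(h+f),\qquad M(h)=X^-(h-f).
\]
By Corollary \ref{coro:lattice}(a), both are non-decreasing in $h$, and $M(h)\le P(h)$. Their disagreement at $x$ is
\[
d_x(h)=\bE[\sigma_x(P(h))-\sigma_x(M(h))]=\langle\sigma_x\rangle^+_{h+f}-\langle\sigma_x\rangle^-_{h-f}\in[0,2].
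\]
If $2L<\|x\|\le4L$, then $\Lambda_L(x)\subset\Lambda$ and $f$ vanishes on $\Lambda_L(x)$. So \eqref{eq:domain} gives
\begin{equation}\label{eq:density}
\E[d_x]\le m(L)\qquad\text{for }2L<\|x\|\le4L .
\end{equation}
For the inner sites we set $\nu=\max_{\|x\|\le2L}\E[d_x]$. The goal of this section is the following estimate.

\begin{proposition}\label{prop:tension}
There are constants $c,C$ with the following property. For every $\theta\in(0,1)$ and all $L=3^N\ge C_\theta$,
\[
cL\,m(9L)\le\E[T]\le C\big(\theta L\,m(L)+L^{4-\alpha}\nu+L^{1-\alpha}\big).
\]
\end{proposition}

The lower bound is proved in Section \ref{subsec:lower}. For the upper bound we raise the field slightly on a block and ask how much of the disagreement in this block survives. Section \ref{subsec:cut} shows that the part which does not survive contributes little to $T$. Section \ref{subsec:blocks} introduces the blocks. Section \ref{subsec:walls} shows that the surviving part can be used to decrease the loss of a wall between $P$ and $M$. A straight wall has expected loss at most of order $Lm(L)$, up to long-range corrections, and the number of available scales grows with $L$. So on some scale very little survives, and in Section \ref{subsec:upper} we use this scale to bound $T$.

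\subsection{The lower bound in Proposition \ref{prop:tension}}\label{subsec:lower}

Since $\partial F^\pm/\partial h_x=\langle\sigma_x\rangle^\pm_h$, we have
\[
T(h)=\int_{-1}^1\sum_xf_x\,\Delta_x^\Lambda(h+sf)\,\md s\ge0 .
\]
For $s\in[0,1]$, formula \eqref{eq:CM} gives
\[
\E\big[\Delta_x^\Lambda(h+sf)+\Delta_x^\Lambda(h-sf)\big]=2e^{-s^2/2}\,\E\big[\Delta_x^\Lambda(h)\cosh(sf\cdot h)\big]\ge\E[\Delta_x^\Lambda].
\]
If $x\in\Lambda_L$, then $\Lambda\subset\Lambda_{9L}(x)$, and so $\Delta_x^\Lambda\ge\Delta_x^{\Lambda_{9L}(x)}$. By periodicity, for $L\ge q$ at least $cL^2$ sites of $\Lambda_L$ attain the maximum in the definition of $m(9L)$. Hence $\E[T]\ge cLm(9L)$. \qed

\subsection{Cutting along a square}\label{subsec:cut}

For $k\ge0$ let $\hat J(k)=\sum_{\|z\|>k}J(z)\le C(1+k)^{2-\alpha}$. For an integer $t\in(3L,4L]$ and a function $a\ge0$ on $\Lambda$ we define
\[
\cut_t(a)=2\sum_{x\in\Lambda_t}\hat J(t-\|x\|)\,a_x .
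\]

\begin{lemma}\label{lem:cut}
Let $Y\le P(h)$ be a state with minus boundary condition, and let $a_x=\bE[\sigma_x(P(h))-\sigma_x(Y)]$. For every integer $t\in(3L,4L]$,
\[
T(h)+\Loss_{h+f}\big(Y\vee_{\Lambda_t}P(h)\big)\le\Loss_{h-f}(Y)+\cut_t(a).
\]
\end{lemma}

\begin{proof}
Write $P=P(h)$. We apply Lemma \ref{lem:exchange} with $B=\Lambda_t$ to the state $P$ in the field $h-f$ and the state $Y$ in the field $h+f$. We have $\bE[e_x]=a_x$ and $e_y\le2$, and $y\notin\Lambda_t$ implies $\|y-x\|>t-\|x\|$. Thus
\begin{align*}
V_{h-f}(P\wedge_{\Lambda_t}Y)+V_{h+f}(Y\vee_{\Lambda_t}P)
&\ge V_{h-f}(P)+V_{h+f}(Y)+2f\cdot a-\cut_t(a)\\
&=V_{h+f}(P)+V_{h-f}(Y)-\cut_t(a).
\end{align*}
The left-hand side is at most $F^+(h-f)+F^-(h+f)-\Loss_{h+f}(Y\vee_{\Lambda_t}P)$. The last line equals $F^+(h+f)+F^-(h-f)-\Loss_{h-f}(Y)-\cut_t(a)$.
\end{proof}

We will average over $t$. For an interval $I$ of integers let $R(I)=\{x:\|x\|\in I\}$ be the corresponding ring. If $I\subset(3L,4L]$, then $|R(I)|\le32L|I|$. Let $\omega(w)=w^{-1}\sum_{k=1}^wk^{3-\alpha}$. Since $\alpha>3$, we have $\omega\le1$ and $\omega(w)\to0$ as $w\to\infty$.

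\begin{lemma}\label{lem:avgcut}
Let $I\subset(3L,4L]$ be an interval of integers, and let $0\le a_x\le\E[d_x]$ for all $x\in\Lambda$. Then
\[
\avg_{t\in I}\cut_t(a)\le\frac C{|I|}\sum_{x\in R(I)}a_x+C\omega(|I|)\,L\,m(L)+CL^{4-\alpha}\nu .
\]
\end{lemma}

\begin{proof}
The sites of $R(I)$ give the first term, because $\hat J$ is summable. By \eqref{eq:density}, the sites with $2L<\|x\|<\min I$ contribute at most
\[
CLm(L)\sum_{k>t-\min I}\hat J(k)\le CLm(L)(t-\min I+1)^{3-\alpha}
\]
to $\cut_t(a)$. Averaging over $t$ gives the second term. The sites with $\|x\|\le2L$ contribute at most $CL^2\hat J(L)\nu$, which gives the third term.
\end{proof}

The next lemma provides states $Y$ that are closer to $P(h)$ than $M(h)$ is. Raising the field may change $M$ at many sites where the two phases agree. The point is that, after taking the minimum with $P(h)$, the loss is controlled by the disagreement alone.

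\begin{lemma}\label{lem:raise}
For all fields $h$ and $v\ge0$,
\[
\Loss_{h-f}\big(M(h+v)\wedge P(h)\big)\le\int_0^1\sum_xv_x\,d_x(h+sv)\,\md s .
\]
\end{lemma}

\begin{proof}
Write $M'=M(h+v)$ and $P=P(h)$. Inequality \eqref{eq:supermodular} gives
\[
V_{h-f+v}(M'\wedge P)+V_{h+f+v}(M'\vee P)\ge F^-(h-f+v)+F^+(h+f)+v\cdot\bE\sigma(P).
\]
The first term on the left is at most $V_{h-f}(M'\wedge P)+v\cdot\bE\sigma(P)$, and the second is at most $F^+(h+f+v)$. Therefore
\[
\Loss_{h-f}(M'\wedge P)\le\big[F^+(h+f+v)-F^+(h+f)\big]-\big[F^-(h-f+v)-F^-(h-f)\big].
\]
The right-hand side equals the integral in the statement.
\end{proof}

\subsection{Blocks}\label{subsec:blocks}

Fix $\theta\in(0,1)$. We choose $\kappa\ge1$, $\gamma$ and $K$, depending only on $\theta$ and $\alpha$, such that
\begin{equation}\label{eq:parameters}
2e^{-\kappa^2\theta/8}\le3^{-3\alpha},\qquad\gamma=\frac{\theta}{128\kappa^2},\qquad K=\Big\lceil\frac1{\gamma\theta}\Big\rceil .
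\end{equation}
Let $n=\lfloor N/2\rfloor$, and assume that $L$ is so large that $L\ge K^2$ and $n\ge K$.

For $0\le j\le n$, let $\cI_j$ be the partition of $(3L,4L]\cap\Z$ into intervals of $3^j$ integers. For $j\ge1$, divide the plane into $k_j=\lceil L/(K3^j)\rceil$ congruent half-open sectors with apex at the origin. Since $K3^j\le L$, we have $k_j\le2L/(K3^j)$. For $I\in\cI_j$, these sectors cut $R(I)$ into a family $\cB(I)$ of {\sl blocks} of level $j$. For such a block $B$ we put
\[
v_B=\gamma3^{-j}\one_B,\qquad Z_B(h)=|B|^{-1/2}\sum_{x\in B}h_x .
\]
We call $B$ {\sl good} if $Z_B(h)\le\kappa$, and {\sl bad} otherwise. Each $x$ with $3L<\|x\|\le4L$ lies in exactly one block of each level $1,\ldots,n$. Let $N_x$ be the number of these blocks that are bad.

\begin{lemma}\label{lem:blocks}
Let $1\le j\le n$ and $I\in\cI_j$.
\begin{enumerate}
\item[(a)] $\displaystyle\sum_{B\in\cB(I)}\sum_{x\in B}\sum_{y\in R(I)\setminus B}J(x-y)\le CL/K$.
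\item[(b)] For $B\in\cB(I)$, $s\in[0,1]$ and $G\ge0$ we have $\E[G(h+sv_B)\one_{\{Z_B(h)\le\kappa\}}]\le5\,\E[G(h)]$.
\item[(c)] For $3L<\|x\|\le4L$ we have $\p(N_x\ge\theta n)\le L^{-\alpha}$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $x$ and $x+z$ lie in different sectors, then $x$ is within distance $\|z\|$ of one of the $k_j$ rays that bound the sectors. Each square $\{\|x\|=t\}$ contains at most $C\|z\|$ sites within this distance of a given ray. So the sum in (a) is at most $Ck_j3^j\sum_z\|z\|J(z)\le CL/K$, where we used $\alpha>3$.

For the other two parts we need the size of a block. Seen from the origin, the angle between consecutive sites of $\{\|x\|=t\}$ lies in $[1/(2t),1/t]$. The angle of a sector lies in $[\pi K3^j/L,2\pi K3^j/L]$. So for $3L<t\le4L$ a sector contains between $8K3^j$ and $52K3^j$ sites of this square, and
\begin{equation}\label{eq:size}
8K9^j\le|B|\le52K9^j .
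\end{equation}
Thus $|v_B|_2^2\le52K\gamma^2\le104\gamma/\theta\le\kappa^{-2}$. With $\rho=s|v_B|_2\le1/\kappa$, formula \eqref{eq:CM} shows that the left-hand side of (b) equals
\[
\E\big[G(h)\one_{\{Z_B\le\kappa+\rho\}}e^{\rho Z_B-\rho^2/2}\big]\le e^{\rho\kappa+\rho^2/2}\,\E[G]\le e^{3/2}\,\E[G]\le5\,\E[G].
\]

For (c), let $B_1,\ldots,B_n$ be the blocks containing $x$, ordered by level. By \eqref{eq:size}, the covariance of $Z_{B_i}$ and $Z_{B_l}$ for $i<l$ is at most $(|B_i|/|B_l|)^{1/2}\le3\cdot3^{i-l}$. So a sum of $k$ of these variables has variance at most $4k$, and it exceeds $\kappa k$ with probability at most $e^{-\kappa^2k/8}$. A union bound over the set of bad levels and \eqref{eq:parameters} give
\[
\p(N_x\ge\theta n)\le2^ne^{-\kappa^2\theta n/8}\le3^{-3\alpha n}\le L^{-\alpha}.\qedhere
\]
\end{proof}

\subsection{Improving walls}\label{subsec:walls}

A {\sl wall in $I$ for the field $h$} is a state $W$ with minus boundary condition such that $M(h)\le W\le P(h)$, whose drift equals that of $P(h)$ at all sites with $\|x\|<\min I$ and that of $M(h)$ at all sites with $\|x\|>\max I$. We evaluate such a wall in the field $h+f$. A wall in $I$ is also a wall in every larger interval.

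By induction on $j$, we construct a wall $W_I(h)$ for every $I\in\cI_j$ and every $h$. For $j=0$ we take the straight wall
\[
W_{\{t\}}(h)=M(h)\vee_{\Lambda_t}P(h).
\]
Now let $I\in\cI_j$ with $j\ge1$, and let $I_1<I_2<I_3$ be the three intervals of $\cI_{j-1}$ that it contains. For $B\in\cB(I)$ define
\[
W_B^\downarrow(h)=W_{I_3}(h)\wedge_BW_{I_1}(h+v_B),\qquad
W_B^\uparrow(h)=W_{I_1}(h)\vee_BW_{I_3}(h-v_B).
\]
The first operation moves the outer wall inwards within $B$, and the second moves the inner wall outwards. Both results are walls in $I$ for the field $h$. Indeed, only sites of $R(I)$ are changed, and we have $W_{I_1}(h+v_B)\ge M(h+v_B)\ge M(h)$ and $W_{I_3}(h-v_B)\le P(h-v_B)\le P(h)$. The gains of the two moves are
\begin{align*}
G_B^\downarrow(h)&=\big(V_{h+f}(W_B^\downarrow(h))-V_{h+f}(W_{I_3}(h))\big)_+,\\
G_B^\uparrow(h)&=\big(V_{h+f}(W_B^\uparrow(h))-V_{h+f}(W_{I_1}(h))\big)_+ .
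\end{align*}
Consider the following three walls in $I$:
\[
W_{I_1}(h)\vee\bigvee_{B:\,G_B^\uparrow(h)>0}W_B^\uparrow(h),\qquad W_{I_2}(h),\qquad W_{I_3}(h)\wedge\bigwedge_{B:\,G_B^\downarrow(h)>0}W_B^\downarrow(h).
\]
We let $W_I(h)$ be the first of them that has the smallest loss. Since the blocks are disjoint, Corollary \ref{coro:lattice}(c) gives
\begin{equation}\label{eq:recursion}
3\Loss_{h+f}(W_I(h))\le\sum_{i=1}^3\Loss_{h+f}(W_{I_i}(h))-\sum_{B\in\cB(I)}\big(G_B^\downarrow(h)+G_B^\uparrow(h)\big).
\end{equation}

\begin{lemma}\label{lem:total}
The total gain over all levels satisfies
\[
\sum_{j=1}^n\avg_{I\in\cI_j}\sum_{B\in\cB(I)}\E\big[G_B^\downarrow+G_B^\uparrow\big]\le C\big(Lm(L)+L^{4-\alpha}\nu\big).
\]
\end{lemma}

\begin{proof}
Let $D_j=\avg_{I\in\cI_j}\E[\Loss_{h+f}(W_I(h))]\ge0$. By \eqref{eq:recursion}, the $j$-th term of the sum is at most $3(D_{j-1}-D_j)$. So the sum is at most $3D_0$. Since $T\ge0$, Lemma \ref{lem:cut} with $Y=M(h)$ gives $\Loss_{h+f}(W_{\{t\}}(h))\le\cut_t(d(h))$. We take expectations and apply Lemma \ref{lem:avgcut} to the whole interval $(3L,4L]$, using \eqref{eq:density}.
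\end{proof}

We now bound the gains from below. For $x\in B$, the disagreement that survives the shift $v_B$ is
\[
d_x^B(h)=\bE\Big[\big(\sigma_x(P(h))-\sigma_x(M(h+v_B))\big)_+\Big].
\]

\begin{lemma}\label{lem:gain}
For $1\le j\le n$ and $I\in\cI_j$,
\[
\gamma3^{-j}\sum_{B\in\cB(I)}\ \sum_{x\in B\cap R(I_2)}\E\big[d_x^B\one_{\{B\text{ good}\}}\big]\le5\sum_{B\in\cB(I)}\E\big[G_B^\downarrow+G_B^\uparrow\big]+\frac{CLm(L)}K .
\]
\end{lemma}

\begin{proof}
Fix $B$ and $h$. We apply Lemma \ref{lem:exchange} to $X=W_{I_3}(h)$ in the field $h+f$ and $X'=W_{I_1}(h+v_B)$ in the field $h+v_B+f$. By construction,
\[
X\wedge_BX'=W_B^\downarrow(h),\qquad X'\vee_BX=W_B^\uparrow(h+v_B).
\]
The function $e=(\sigma(X)-\sigma(X'))_+$ has the following three properties.
\begin{itemize}
\item It vanishes outside $R(I)$. At sites with $\|x\|<\min I$, the two states agree with $P(h)\le P(h+v_B)$. At sites with $\|x\|>\max I$, including those outside $\Lambda$, they agree with $M(h)\le M(h+v_B)$.
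\item We have $\bE[e_x]\le d_x(h)$, because $X\le P(h)$ and $X'\ge M(h)$.
\item For $x\in B\cap R(I_2)$ we have $\bE[e_x]=d_x^B(h)$. Indeed, $\max I_1<\|x\|<\min I_3$, so at $x$ the state $X$ agrees with $P(h)$ and the state $X'$ agrees with $M(h+v_B)$.
\end{itemize}
Since $e\le2$, Lemma \ref{lem:exchange} yields
\[
G_B^\downarrow(h)+G_B^\uparrow(h+v_B)\ge\gamma3^{-j}\sum_{x\in B\cap R(I_2)}d_x^B(h)-2\sum_{x\in B}d_x(h)\sum_{y\in R(I)\setminus B}J(x-y).
\]
We multiply by $\one_{\{Z_B(h)\le\kappa\}}$, take expectations and sum over $B$. Lemma \ref{lem:blocks}(b) removes the shift on the left-hand side at the cost of a factor $5$. The last term is bounded by \eqref{eq:density} and Lemma \ref{lem:blocks}(a).
\end{proof}

\subsection{The upper bound in Proposition \ref{prop:tension}}\label{subsec:upper}

For $I\in\cI_j$ with $j\ge1$ define
\[
Q(I)=3^{-j}\sum_{B\in\cB(I)}\ \sum_{x\in B\cap R(I_2)}\E\big[d_x^B\one_{\{B\text{ good}\}}+d_x\one_{\{B\text{ bad}\}}\big].
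\]
We first bound $\sum_{j=1}^n\avg_{I\in\cI_j}Q(I)$. By Lemmas \ref{lem:total} and \ref{lem:gain}, the good blocks contribute at most
\[
\frac C\gamma\big(Lm(L)+L^{4-\alpha}\nu\big)+\frac{Cn}{\gamma K}Lm(L)\le C\theta n\big(Lm(L)+L^{4-\alpha}\nu\big),
\]
where we used $n\ge K\ge1/(\gamma\theta)$. Since $3^j|\cI_j|=L$, the bad blocks contribute at most
\[
\frac1L\sum_{3L<\|x\|\le4L}\E[d_xN_x]\le CL\big(\theta n\,m(L)+2nL^{-\alpha}\big),
\]
by \eqref{eq:density} and Lemma \ref{lem:blocks}(c). Hence there are a level $j\in(n/2,n]$ and an interval $I\in\cI_j$, both deterministic, with
\begin{equation}\label{eq:goodscale}
Q(I)\le C\big(\theta Lm(L)+L^{4-\alpha}\nu+L^{1-\alpha}\big).
\end{equation}

For this interval we define
\[
Y(h)=M(h)\vee\bigvee_{B\in\cB(I)\text{ good}}\big(M(h+v_B)\wedge P(h)\big).
\]
This state has minus boundary condition, and $M(h)\le Y(h)\le P(h)$. We apply Corollary \ref{coro:lattice}(b) and Lemma \ref{lem:raise}, and then Lemma \ref{lem:blocks}(b) and \eqref{eq:density}. This gives
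\begin{align*}
\E[\Loss_{h-f}(Y(h))]&\le\gamma3^{-j}\sum_{B\in\cB(I)}\sum_{x\in B}\int_0^1\E\big[d_x(h+sv_B)\one_{\{Z_B(h)\le\kappa\}}\big]\,\md s\\
&\le5\gamma3^{-j}|R(I)|\,m(L)\le C\theta Lm(L).
\end{align*}
Let $a_x=\E\,\bE[\sigma_x(P(h))-\sigma_x(Y(h))]$. The inner expectation is always at most $d_x(h)$, and it is at most $d_x^B(h)$ if $x$ lies in a good block $B\in\cB(I)$. So $a_x\le\E[d_x]$ and $\sum_{x\in R(I_2)}a_x\le3^jQ(I)$. We now take expectations in Lemma \ref{lem:cut}, average over $t\in I_2$, and apply Lemma \ref{lem:avgcut} to $I_2$. We obtain
\[
\E[T]\le C\theta Lm(L)+CQ(I)+C\omega(3^{j-1})Lm(L)+CL^{4-\alpha}\nu .
\]
Since $j>n/2$, we have $\omega(3^{j-1})\le\theta$ for $L\ge C_\theta$. Together with \eqref{eq:goodscale}, this proves the proposition. \qed

\section{The proof of Theorem \ref{theo:main}}\label{sec:proof}

Proposition \ref{prop:tension} bounds $m(9L)$ by a small multiple of $m(L)$ and an error involving $\nu$. Lemma \ref{lem:response} bounds $\nu$ by the values of $m$ on smaller scales. We combine the two estimates and improve the exponent in finitely many steps. The corollaries are proved afterwards.

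\begin{proof}[Proof of Theorem \ref{theo:main}]
Let $L=3^N$ and $s=1/(2L+1)$. For $\|x\|\le2L$, inequality \eqref{eq:domain} and monotonicity in the field give
\[
d_x(h)\le\langle\sigma_x\rangle^+_{\Lambda_L(x),h+s}-\langle\sigma_x\rangle^-_{\Lambda_L(x),h-s}.
\]
By Lemma \ref{lem:response} we therefore have, for every $p>1$,
\[
\nu\le m(L)+C_pL^{-1}\chi_p(N),\qquad\text{where }\ \chi_p(N)=1+\sum_{i=0}^{N-1}3^im(3^i)^{1-1/p}.
\]
Proposition \ref{prop:tension} now gives $m(9L)\le C(\theta+L^{3-\alpha})m(L)+C_pL^{2-\alpha}\chi_p(N)$ for $L\ge C_\theta$. We fix $\theta$ small enough.  Then for all large $N$,
\begin{equation}\label{eq:main recursion}
m(9L)\le9^{-\alpha}m(L)+C_pL^{2-\alpha}\chi_p(N).
\end{equation}

Call $b\ge0$ {\sl admissible} if $3^{bN}m(3^N)$ is bounded by a constant depending only on $\alpha,J_0,q$ and $b$. Suppose that $b\le\alpha-2$ and that the last term of \eqref{eq:main recursion} is at most $CL^{-b}$. Then
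\[
(9L)^bm(9L)\le9^{-2}L^bm(L)+C
\]
for all large $N$. Since $m\le2$, it follows that $b$ is admissible.

The value $b=0$ is admissible. Suppose that $b\le1$ is admissible, and choose $p>1$ with $1/p\le(\alpha-3)/4$. Then $\chi_p(N)\le CL^{1-b+(\alpha-3)/4}$. So the last term of \eqref{eq:main recursion} is at most $CL^{-b'}$, where $b'=b+\frac34(\alpha-3)\le\alpha-2$, and $b'$ is admissible. After finitely many such steps we reach an admissible value $b>1$. We then choose $p$ with $b(1-1/p)>1$. For this choice $\chi_p(N)$ is bounded, and hence $\alpha-2$ is admissible. Since $m$ is non-increasing, the bound extends from powers of $3$ to all $L\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:ising}]
The upper bound is Theorem \ref{theo:main}. For the lower bound let $b_x=\sum_{y\notin\Lambda_L}|x-y|^{-\alpha}$ and $\Sigma=\sum_{z\neq0}|z|^{-\alpha}$, so that $cL^{2-\alpha}\le b_0\le\Sigma$. The plus boundary condition in the field $h$ gives the same measure as the minus boundary condition in the field $h+2b$. Fix the field outside the origin and let $\varphi(h_0)=\langle\sigma_0\rangle^-_{\Lambda_L,h}$. By monotonicity in the field,
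\[
\Delta_0^{\Lambda_L}(h)\ge\varphi(h_0+2b_0)-\varphi(h_0).
\]
The function $\varphi$ is non-decreasing. Conditioning on the other spins shows that $\varphi(\Sigma+1)\ge\tanh\beta$ and $\varphi(-\Sigma-1)\le-\tanh\beta$. Let $c'>0$ be the minimum of the density of $h_0$ on $[-3\Sigma-1,\Sigma+1]$. The mean of the right-hand side over $h_0$ is
\[
\int\p(y-2b_0\le h_0<y)\,\varphi'(y)\,\md y\ge4c'b_0\tanh\beta .
\]
This proves the lower bound for $\beta<\infty$, and the case $\beta=\infty$ follows by taking the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:smooth}]
By rescaling we can assume $\eps=1$. The limits exist by \eqref{eq:domain}, and they agree because $m(L)\to0$. They equal $\sum_{i\ge0}\E[\psi_i]$, with $\psi_i$ as in \eqref{eq:psi}. Formula \eqref{eq:psi shift} holds for every $\bar h$ and every $\beta\in(0,\infty]$, with $Z$ the centered and normalized sum of the field. It shows that $\E[\psi_i]$ is a smooth function of $\bar h$, with $k$-th derivative $(2\cdot3^i+1)^k\,\E[\psi_i\,\mathrm{He}_k(Z)]$, where $\mathrm{He}_k$ is the $k$-th Hermite polynomial. By H\"older's inequality and Theorem \ref{theo:main}, the absolute value of this derivative is at most
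\[
C_{k,p}\,3^{i(k-(\alpha-2)(1-1/p))},
\]
uniformly in $\bar h$ and $\beta$. For $k<\alpha-2$ and large $p$ these bounds are summable in $i$, so the series can be differentiated term by term.
\end{proof}

\section{Interactions of finite range}\label{sec:finite}

We finish with the proof of Theorem \ref{theo:exp}. We first express $\Delta_x^\Lambda$ through a connection event, and then cover a long connection by disjoint boxes. Let $\vartheta>0$ be the smallest distance between two points of $S$, and let the range $r$ be a positive integer.

Fix $\beta<\infty$ and $h$. For a finite set $\Lambda$, let $\sigma$ and $\sigma'$ be independent samples of $\mu^+_{\Lambda,h}$ and $\mu^-_{\Lambda,h}$. For an edge $e=\{x,y\}$ with $0<\|x-y\|\le r$ put
\[
A_e=\Phi_e(\sigma_x,\sigma_y)+\Phi_e(\sigma'_x,\sigma'_y),\qquad A'_e=\Phi_e(\sigma_x,\sigma'_y)+\Phi_e(\sigma'_x,\sigma_y).
\]
Given the spins, we open the edges independently with probabilities $1-e^{-\beta(A_e-A_e')_+}$. We write $\mathbf P_\Lambda$ for the joint law. By \eqref{eq:ferro}, the difference $\sigma-\sigma'$ is non-zero and has the same sign at the two ends of an open edge. We call an open edge {\sl positive} if this sign is positive. For $x\in D\subset\Lambda$, let $\cA(x,D)$ be the event that a path of positive edges joins $x$ to $D^c$. This event depends only on the edges that meet $D$ and on the spins at their ends.

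\begin{lemma}\label{lem:swap}
\begin{enumerate}
\item[(a)] For $x\in\Lambda$ we have $\vartheta\,\mathbf P_\Lambda(\cA(x,\Lambda))\le\Delta_x^\Lambda\le2\,\mathbf P_\Lambda(\cA(x,\Lambda))$.
\item[(b)] If $D_1,\ldots,D_k\subset\Lambda$ have pairwise distance larger than $r$, and $x_i\in D_i$, then
\[
\mathbf P_\Lambda\Big(\bigcap_{i=1}^k\cA(x_i,D_i)\Big)\le\prod_{i=1}^k\vartheta^{-1}\Delta_{x_i}^{D_i}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the joint weight of the spins and of the edges meeting $\Lambda$, a closed edge contributes the factor $e^{\beta\min(A_e,A_e')}$. This factor does not change if we exchange $\sigma$ and $\sigma'$ at one or both ends of $e$. The factor of an open edge does not change if we exchange them at both ends, and the one-site factors are symmetric. So if the open cluster of $x$ is contained in $\Lambda$, then exchanging $\sigma$ and $\sigma'$ on it preserves the weight and reverses the sign of $\sigma_x-\sigma'_x$. Otherwise the cluster contains a site of $\Lambda^c$, where $\sigma-\sigma'=2$, and this happens exactly on $\cA(x,\Lambda)$. Hence $\Delta_x^\Lambda$ is the mean of $(\sigma_x-\sigma_x')\one_{\cA(x,\Lambda)}$. On this event $\vartheta\le\sigma_x-\sigma'_x\le2$, which proves (a).

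If $\sigma>\sigma'$ at both ends of $e$, then $A_e-A_e'$ is the mixed difference of $\Phi_e$ over the rectangle $[\sigma'_x,\sigma_x]\times[\sigma'_y,\sigma_y]$. By \eqref{eq:ferro} it does not decrease when the rectangle is enlarged. Therefore $p_i=\mathbf P_\Lambda(\cA(x_i,D_i)\mid\sigma,\sigma')$ is non-decreasing in $\sigma$ and non-increasing in $\sigma'$. No edge meets two of the sets $D_i$. So the probability in (b) is the mean of $\prod_ip_i$, and the $p_i$ are independent given the spins outside $\bigcup_iD_i$. By stochastic monotonicity, the conditional mean of $p_i$ is largest when $\sigma=1$ and $\sigma'=-1$ outside $D_i$. In that case it equals $\mathbf P_{D_i}(\cA(x_i,D_i))$, which is at most $\vartheta^{-1}\Delta_{x_i}^{D_i}$ by (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:exp}]
Since the range is finite, \eqref{eq:ferro} holds with $\alpha=5$ for a suitable $J_0$. Thus $m(\ell)\le C\ell^{-3}$ by Theorem \ref{theo:main}. We can therefore fix an integer $\ell$, not depending on $\beta$ or $\bar h$, with
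\[
(4\ell+4r+1)^2\,\vartheta^{-1}m(\ell)\le e^{-1}.
\]
Let $x\in\Z^2$ and $k=\lfloor L/(2\ell+2r)\rfloor$. We may assume $k\ge1$. On the event $\cA(x,\Lambda_L(x))$, take a positive path from $x$ to $\Lambda_L(x)^c$. Put $x_1=x$, and for $i<k$ let $x_{i+1}$ be the vertex that follows the last visit of the path to $\Lambda_{2\ell+r}(x_i)$. Then $\|x_{i+1}-x_i\|\le2\ell+2r$. By induction, $\Lambda_{2\ell+r}(x_i)\subset\Lambda_L(x)$ for all $i\le k$, so these vertices are well defined.

The vertices $x_1,\ldots,x_k$ have pairwise distance larger than $2\ell+r$. So the boxes $D_i=\Lambda_\ell(x_i)$ satisfy the assumption of Lemma \ref{lem:swap}(b), and all the events $\cA(x_i,D_i)$ occur. There are at most $(4\ell+4r+1)^{2k}$ possible sequences $x_1,\ldots,x_k$. For each of them, the variables $\Delta_{x_i}^{D_i}$ depend on disjoint parts of the field and are thus independent. Lemma \ref{lem:swap} and a union bound give
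\[
m(L)\le2\Big((4\ell+4r+1)^2\,\vartheta^{-1}m(\ell)\Big)^k\le2e^{-k}.\qedhere
\]
\end{proof}

\end{document}
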